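\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{introA}{Infinite Dimensional Nullspace: Theorem}
\newtheorem{introB}[introA]{Finite Dimensional Nullspace: Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Positive Curvature and Infinite Dimensional $L^2$ Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define \emph{warped Cheeger metrics}, in which the orbits of an $Sp(1)$ action on a convex hypersurface are shrunk by an amount that varies from point to point, and we give a pointwise criterion for these metrics to have positive sectional curvature.

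Our first result is that $\R^{2p}$, for every $p\geq 6$, carries a complete metric of positive sectional curvature whose Hodge Laplacian on $p$-forms has infinite dimensional $L^2$ nullspace. The harmonic forms tend to zero at infinity. Thus Gromov's Betti number theorem does not extend to $L^2$ cohomology, and the finiteness theorem of Colding and Minicozzi does not extend to differential forms, even in positive sectional curvature. Up to a power of the logarithm, the metrics have Euclidean volume growth and quadratic curvature decay. Our second result shows that the logarithm cannot be removed from the curvature bound: nonnegative curvature with quadratic decay forces the nullspace to be finite dimensional. We also prove finiteness for closed and coclosed $2$-forms of polynomial growth, assuming only nonnegative sectional curvature.
\end{abstract}

\section{Introduction}

Cheeger and Gromoll proved in 1972 that a complete noncompact manifold of nonnegative sectional curvature has the topology of a vector bundle over a closed manifold \cite{cg}. In 1981 Gromov bounded its Betti numbers in terms of the dimension alone \cite{gromov}. An analytic finiteness theorem followed in 1997, when Colding and Minicozzi proved Yau's conjecture: if the Ricci curvature is nonnegative, the harmonic functions of any fixed polynomial growth form a finite dimensional space \cite{cm}. Li's proof \cite{li} applies to harmonic $1$-forms, and to forms of every degree if the curvature operator is nonnegative. For extensions, see \cite{tam}, \cite{cs} and the recent paper \cite{cui}. A Ricci bound does not suffice in higher degree. The Ricci flat manifolds of Anderson, Kronheimer and LeBrun \cite{akl} have infinitely many independent $L^2$ harmonic $2$-forms, which come from their infinite topology. Nonnegative sectional curvature lies between these two hypotheses and excludes infinite topology. It is therefore natural to ask whether it controls harmonic forms.

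This question also arises in spectral convergence. In extending the work of Cheeger and Colding \cite{cc} from functions to forms, Rowlett \cite{rowlett} considered degenerations modeled on an asymptotically conic space $Z$ and assumed that the Laplacian of $Z$ has no $L^2$ nullspace. For the Hodge Laplacian, this nullspace contributes eigenvalues which tend to zero; see Ann\'e and Takahashi \cite{at}. When metrics degenerate with sectional curvature bounded below, the model spaces obtained by rescaling are nonnegatively curved, but they need not be asymptotically conic. Their nullspace need not vanish. For example, the Taub--NUT metric has an $L^2$ harmonic $2$-form \cite{hitchin}, and it is bi-Lipschitz to a nonnegatively curved metric on $\R^4$. The nullspace is finite dimensional for conic and fibred boundary ends, by Hausel, Hunsicker and Mazzeo \cite{hhm}, and for ends of bounded curvature which are close to rays, by Lott \cite{lott1}. Carron's notes \cite{carron} survey such results. To our knowledge, finite dimensionality under nonnegative sectional curvature has remained undecided. We show that it fails, and we locate the rate of curvature decay at which it begins to fail.

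We first fix notation. Throughout, $r$ is the distance to a base point $o$, and $B_R=\{r<R\}$.

\begin{definition}
Let $Z$ be a complete connected Riemannian manifold. We write $\cH^p(Z)$ for the space of closed and coclosed $p$-forms in $L^2$. This is the $L^2$ nullspace of the Hodge Laplacian, and it is isomorphic to the reduced $L^2$ cohomology. For $d\geq 0$ we write $\cP^p_d(Z)$ for the space of closed and coclosed $p$-forms $\omega$ with $|\omega|=O((1+r)^d)$.
\end{definition}

We prove two theorems.

\begin{introA}
Let $p\geq 6$ and $n=2p$. There is a complete smooth metric $g$ on $\R^n$ with positive sectional curvature such that
$$\dim \cH^p(\R^n,g)=\infty .$$
Every element of $\cH^p(\R^n,g)$ tends to zero at infinity. Moreover, there are constants $C$ and $N$ such that for $r,R\geq 2$,
\begin{equation}\label{eq:logs}
\sec \leq C\,\frac{(\log r)^N}{r^2},\qquad \vol B_R\geq \frac{R^n}{C(\log R)^N}.
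\end{equation}
\end{introA}

\begin{corollary}\label{cor}
Whenever $6\leq p\leq n-6$, there is a complete $n$-manifold $Z$ with $0\leq\sec\leq 1$ for which both $\cH^p(Z)$ and $\cP^p_0(Z)$ are infinite dimensional.
\end{corollary}

The second theorem limits the possible examples.

\begin{introB}
Let $Z$ be a complete connected noncompact $n$-manifold with $\sec\geq 0$.
\begin{enumerate}
\item If $\sec\leq K/r^2$ outside a compact set, then $\dim\cH^p(Z)\leq C(n,K)$ for every $p$.
\item If $p\leq 2$ or $p\geq n-2$, then $\dim \cP^p_d(Z)\leq C(n,d)$. If in addition the curvature is bounded, then $\dim\cH^p(Z)\leq C(n)$ in these degrees.
\end{enumerate}
\end{introB}

\textbf{Remark:} By the first part, the curvature decay in (\ref{eq:logs}) is optimal up to the logarithmic factor. By the second, no example as in Corollary \ref{cor} exists in dimension at most $5$. We do not decide the dimensions $6\leq n\leq 11$, nor the degrees $3,4,5$ and their duals.

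\medskip

Our manifolds are fibred, away from a set of measure zero, by $7$-spheres over a convex domain. On each sphere the horizontal directions of the Hopf fibration are scaled by $a$ and the vertical directions by $b$. Positive curvature requires, roughly, that $a$ and $b$ be concave. The squared $L^2$ norm of the Chern--Simons $3$-form on the sphere is comparable to $a^4/b^3$. Unlike a concave function, this quotient can be large along infinitely many separate channels running out to infinity. Each channel produces a harmonic form.

Shrinking orbits by a constant amount is Cheeger's construction \cite{cheeger}, which Lott used to produce small eigenvalues on forms \cite{lott2}. The room to vary the amount comes from the fatness of the Hopf fibration, in the sense of Weinstein \cite{weinstein}. In Theorem 2, the first part uses integration by parts against a primitive, as in \cite{hitchin}, and the second applies Li's counting argument \cite{li} to primitives.

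Section 2 introduces warped Cheeger metrics and the curvature criterion. Sections 3 and 4 collect the geometric and analytic tools. Theorem 1 and its corollary are proven in section 5, and Theorem 2 in section 6.

\section{Warped Cheeger Metrics}

The construction starts from two functions on a convex set. Let $\HH$ denote the quaternions, with imaginary units $e_1,e_2,e_3$, and let $S^3=Sp(1)\subset\HH$ have the unit round metric.

\begin{definition}\label{def:adm}
Let $\Omega\subset\R^m$ be a closed convex set with nonempty interior $\Omega^\circ$, and let $\rho$ and $\phi$ be smooth functions on $\Omega$. Assume that $\rho>0$ on $\Omega^\circ$, while $\rho=0$ and $\nabla\rho\neq0$ on $\partial\Omega$. Let
$$Z=\{(x,y)\in\Omega\times\HH^2 : |y|^2=\rho(x)\},$$
and let $g_0$ be the metric induced on $Z$ by $\R^{m+8}$. The pair $(\rho,\phi)$ is \emph{admissible} if the following hold.
\begin{enumerate}
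\item The second fundamental form $\II$ of $Z$, for the outward normal, is positive definite.
\item $\phi$ is positive and concave, and $|\nabla\phi|\leq1$.
\item $3\rho\,|\nabla\rho|\,|\nabla\phi|\leq\phi^3$.
\end{enumerate}
\end{definition}

\begin{definition}
Give $Z\times S^3$ the warped product metric $g_0+\phi^2g_{S^3}$. The group $Sp(1)$ acts freely and isometrically by $(x,y,u)\cdot e=(x,ye,e^{-1}u)$, and the map $(x,y,u)\mapsto(x,yu)$ identifies the quotient with $Z$. The quotient metric $g$ on $Z$ is the \emph{warped Cheeger metric} of $(\rho,\phi)$.
\end{definition}

\textbf{Remarks}
\begin{enumerate}
\item Let $Y_j=(0,ye_j)$. These Killing fields of $g_0$ are orthogonal and have length $|y|$. Pulling back a covector to a point with $u=1$ gives
$$g^{-1}=g_0^{-1}+\phi^{-2}\sum_{j=1}^3Y_j\otimes Y_j .$$
Hence $g\leq g_0$, and the proper map $x:(Z,g)\to\R^m$ is $1$-Lipschitz. In particular $g$ is complete.

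\item The part of $Z$ where $y\neq0$ is $\Omega^\circ\times S^7$. Split the round metric of $S^7$ into its horizontal and vertical parts $g_H+g_V$ for the Hopf action. Then
\begin{equation}\label{eq:metric}
g=\bar g+a^2g_H+b^2g_V,\qquad a=\sqrt\rho,\qquad \frac1{b^2}=\frac1{a^2}+\frac1{\phi^2},\qquad \bar g=|dx|^2+da^2 .
\end{equation}
\end{enumerate}

The warped product generally has planes of negative curvature. The next lemma shows that none of them is horizontal. We write $\nabla^2$ for the Euclidean Hessian.

\begin{lemma}\label{lem:curv}
The warped Cheeger metric of an admissible pair satisfies
$$0<\sec\leq C\left(|\II|^2+\phi^{-2}+\phi^{-1}|\nabla^2\phi|\right),$$
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
Every orbit meets $\{u=1\}$, so we work at such a point. Write tangent vectors as $(v,\xi)$, where $v\in TZ$ and $\xi\in\R^3$ lists the components in the orthonormal frame $e_j/\phi$. The orbit is spanned by the Killing fields $K_j=(Y_j,-e_j)$. Therefore $(v,\xi)$ is horizontal exactly when
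$$\xi_j=A_j(v):=\phi^{-1}\langle v,Y_j\rangle ,\qquad j=1,2,3.$$
A horizontal plane thus projects injectively to $TZ$. Choose a basis $X=(v,\xi)$, $X'=(w,\eta)$ of this plane such that $v,w$ are orthonormal for $\II$. By the Gauss equation, $R_{g_0}(v,w,w,v)=1$. Put $\zeta_j=\eta_jv-\xi_jw$. The curvature formula for warped products \cite[Chapter 9]{besse} reads
\begin{equation}\label{eq:warp}
R(X,X',X',X)=R_{g_0}(v,w,w,v)-\frac1\phi\sum_{j=1}^3\Hess_{g_0}\phi(\zeta_j,\zeta_j)
+\frac{1-|d\phi|_{g_0}^2}{\phi^2}\,|\xi\wedge\eta|^2 .
\end{equation}
The last term is nonnegative.

The outward unit normal of $Z$ is $(-\nabla\rho,2y)/W$, where $W^2=|\nabla\rho|^2+4\rho$. Hence $\II=(2|dy|^2-\nabla^2\rho)/W$ on $TZ$, and
\begin{equation}\label{eq:hess}
\Hess_{g_0}\phi=\nabla^2\phi+\frac{\langle\nabla\rho,\nabla\phi\rangle}{W}\,\II\leq\frac{|\nabla\rho|\,|\nabla\phi|}{W}\,\II .
\end{equation}
Suppose $y\ne0$. The tangent space of the sphere $\{x=\mathrm{const}\}$ and its orthogonal complement in $TZ$ are also orthogonal for $\II$. On the first space $\II=2g_0/W$. On the second, $\II$ is positive and $A_j$ vanishes. Consequently
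$$A_j(v')^2\leq\frac{\rho W}{2\phi^2}\,\II(v',v')\qquad\text{for all }v'\in TZ.$$
This also holds when $y=0$, since then $A_j=0$. As $v,w$ are orthonormal for $\II$,
$$\II(\zeta_j,\zeta_j)=A_j(v)^2+A_j(w)^2\leq\frac{\rho W}{2\phi^2}.$$
Inserting this in (\ref{eq:warp}) and (\ref{eq:hess}) gives
$$R(X,X',X',X)\geq1-\frac{3\rho\,|\nabla\rho|\,|\nabla\phi|}{2\phi^3}\geq\frac12 .$$
By O'Neill's formula, $g$ has positive sectional curvature.

For the upper bound, (\ref{eq:warp}) and (\ref{eq:hess}) give the stated estimate for the warped product. For orthonormal horizontal fields $X,X'$, O'Neill's formula adds three times the squared length of the vertical part of $\nabla_XX'$. We have $\langle\nabla_XX',K_j\rangle=-\langle X',\nabla_XK_j\rangle$. The $K_j$ are orthogonal, have length at least $\phi$, and satisfy $|\nabla K_j|\leq C(1+|\nabla\phi|)$. The added term is therefore at most $C\phi^{-2}$.
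\end{proof}

\section{Geometric Preliminaries}

From now on $\chi:\R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{The Chern--Simons form of the Hopf fibration}

On $S^7\subset\HH^2$ write $\bar y_1dy_1+\bar y_2dy_2=\sum_j\theta_je_j$, so that $g_V=\sum_j\theta_j^2$. The structure equations are
$$d\theta_1=2\kappa_1-2\theta_2\wedge\theta_3\quad\text{and cyclically},\qquad \kappa_i\wedge\kappa_j=2\delta_{ij}\,\nu .$$
Here the $\kappa_j$ are horizontal $2$-forms with $|\kappa_j|^2=2$, and $\nu$ is a horizontal $4$-form of unit length. By $Sp(2)$ invariance it is enough to check this at $y=(1,0)$, where $2\sum_j\kappa_je_j=d\bar y_2\wedge dy_2$.

Let $\Xi$ be the cyclic sum of $\theta_2\wedge\theta_3\wedge\kappa_1$. The structure equations give $d\kappa_1=2\kappa_2\wedge\theta_3-2\theta_2\wedge\kappa_3$, and then
$$d(\theta_1\wedge\theta_2\wedge\theta_3)=2\Xi,\qquad d\sum_j\theta_j\wedge\kappa_j=12\nu+2\Xi .$$
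So the Chern--Simons form $c=\theta_1\wedge\theta_2\wedge\theta_3-\sum_j\theta_j\wedge\kappa_j$ satisfies
\begin{equation}\label{eq:cs}
dc=-12\nu,\qquad d\nu=0,\qquad \int_{S^7}c\wedge\nu=\pm\vol(S^7).
\end{equation}

In the metric (\ref{eq:metric}) we have $b\leq a$, so $|c|^2\leq7b^{-6}$ and $|\nu|^2=a^{-8}$. The volume element is $a^4b^3\,dV_{\bar g}\,dV_{S^7}$. Thus for any form $u$ on $\Omega^\circ$,
\begin{equation}\label{eq:norms}
\|u\wedge c\|^2\leq C\int h\,|u|_{\bar g}^2\,dV_{\bar g},\qquad
\|u\wedge\nu\|^2\leq C\int h^{-1}|u|_{\bar g}^2\,dV_{\bar g},\qquad h:=\frac{a^4}{b^3}.
\end{equation}

\subsection{The Busemann function}\label{sec:bus}

The rest of this section is needed only for Theorem 2. Let $Z$ be any complete connected noncompact $n$-manifold with $\sec\geq0$. Its Betti numbers are at most $C(n)$ \cite{cg}, \cite{gromov}. Let
$$\beta(x)=\sup_\gamma\lim_{s\to\infty}\big(s-\mathrm{dist}(x,\gamma(s))\big),$$
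where $\gamma$ ranges over the rays from $o$. This function is convex \cite{cg} and $1$-Lipschitz, and $\beta(o)=0$. Moreover $\beta/r\to1$ at infinity. Indeed, segments from $o$ to a divergent sequence $x_i$ subconverge to a ray $\gamma$, and Toponogov's theorem gives $\mathrm{dist}(x_i,\gamma(r(x_i)))=o(r(x_i))$.

The downward gradient flow $\Phi_s$ of $\beta$ exists for $s\geq0$. Each $\Phi_s$ is $1$-Lipschitz, the flow lines have speed at most $1$, and $\beta$ decreases along them at a rate equal to the square of its descending slope \cite{shar}, \cite{petrunin}. By convexity this slope is at least $\beta/r$, which exceeds $1/2$ outside a compact sublevel set $Z_0$ of $\beta$. Hence, for large $R$,
\begin{equation}\label{eq:flow}
\Phi_s(B_R)\subset B_{2R}\ \text{ for all } s\geq0,\qquad \Phi_{4R}(B_R)\subset Z_0 .
\end{equation}

\subsection{Cross sections under quadratic curvature decay}

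\begin{lemma}\label{lem:cross}
Suppose also that $\sec\leq K/r^2$ outside a compact set. There is $C=C(n,K)$ such that for all large $R$ there is a smooth function $\beta_R$ on $\{R\leq r\leq4R\}$ with
$$|\beta_R-r|\leq R/10,\qquad 1/2\leq|\nabla\beta_R|\leq C,\qquad|\Hess\beta_R|\leq C/R .$$
For $s\in[2R,3R]$, the level set $\Sigma_s=\{\beta_R=s\}$ is a closed hypersurface with $|\sec|\leq C/R^2$. It has at most $C$ components, each of intrinsic diameter at most $CR$.
\end{lemma}

\begin{proof}
Let $l=\vartheta R$, where $\vartheta=\vartheta(n,K)$ is small. Let $dV_x$ be the volume element of $\exp_x^*g$, and set
$$\beta_R(x)=\frac{\int_{T_xZ}\chi(|v|/l)\,\beta(\exp_xv)\,dV_x(v)}{\int_{T_xZ}\chi(|v|/l)\,dV_x(v)} .$$
Then $|\beta_R-\beta|\leq2l$, which gives the first estimate for large $R$.

Fix $x$ and pull everything back by $\exp_x$ to the ball of radius $10l$ in $T_xZ$. There are no conjugate points in this ball. Near the origin, the lift of $\beta_R$ is the average of the lift of $\beta$ against the kernel $\chi(\mathrm{dist}(\cdot,\cdot)/l)$. Subtract the constant $\beta(x)$ and differentiate the kernel. Hessian comparison gives $|\nabla\beta_R|\leq C(n)$ and $|\Hess\beta_R|\leq C(n)/l$.

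For the lower bound, rescale so that $l=1$. Given $\epsilon>0$, we can choose $\vartheta$ depending on $\epsilon$ and $K$, and then $R$ large, so that two things hold. First, $|\sec|\leq\epsilon^4$ on $B(x,1/\epsilon)$. Second, $\beta$ decreases at rate at least $1-\epsilon$ along the first $1/\epsilon$ of a segment from $x$ to $o$; this uses convexity and $\beta/r\to1$. We claim that these imply $|\nabla\beta_R|(x)\geq1/2$ once $\epsilon\leq\epsilon(n)$.

Otherwise, take counterexamples with $\epsilon\to0$. The metrics $\exp_x^*g$ converge locally uniformly to the Euclidean metric, and their injectivity radii tend to infinity on compact sets \cite{cgt}. The lifts of $\beta-\beta(x)$ subconverge to a convex $1$-Lipschitz function $\beta_\infty$ with $\beta_\infty(-se)=-s$ for some unit vector $e$ and all $s\geq0$. Letting $s\to\infty$ in the Lipschitz bound gives $\beta_\infty\leq\langle\cdot,e\rangle$, and convexity forces equality. A linear function equals its own radial average, so the lifts of $\beta_R-\beta(x)$ have the same limit. By the Hessian bound, their derivatives at the origin in the direction $e$ tend to $1$. This is a contradiction.

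The curvature bound for $\Sigma_s$ now follows from the Gauss equation. If two points of $\Sigma_s$ are within $R/10$ in $Z$, the flow of $\nabla\beta_R/|\nabla\beta_R|^2$ projects a segment between them to a curve in $\Sigma_s$ of length at most $CR$. By the Bishop--Gromov inequality, $B_{4R}$ is covered by $C(n)$ balls of radius $R/20$. So $\Sigma_s$ is a union of $C(n)$ sets of intrinsic diameter at most $CR$, which proves the last assertion.
\end{proof}

\section{Analytic Preliminaries}

\subsection{Detecting harmonic forms}

The following standard duality argument spares us from solving any equation.

\begin{lemma}\label{lem:pair}
Let $Z$ be a complete oriented $n$-manifold. Let $\omega_i$ and $\Theta_i$, $i\geq1$, be smooth closed $L^2$ forms of degrees $p$ and $n-p$. Suppose that $\int_Z\omega_i\wedge\Theta_j$ vanishes for $i\neq j$ and does not vanish for $i=j$. Then $\dim\cH^p(Z)=\infty$.
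\end{lemma}

\begin{proof}
By the Hodge--Kodaira decomposition (see \cite{carron}), the space of closed $L^2$ $p$-forms is $\cH^p(Z)\oplus\overline{dC_0^\infty}$. The functional $\omega\mapsto\int\omega\wedge\Theta_j$ is continuous on $L^2$, and it vanishes on the second summand by Stokes' theorem. The harmonic parts of the $\omega_i$ are therefore linearly independent.
\end{proof}

\subsection{Bochner estimates}

We use two known consequences of the Bochner formula.

The first is the mean value inequality \cite{libook}. Let $Z$ be complete with $\mathrm{Ric}\geq0$, and let $\alpha$ be a form with $\Delta\alpha=0$ on $B(x,s)$. Then
\begin{equation}\label{eq:mv}
|\alpha(x)|^2\leq\frac{C}{\vol B(x,s)}\int_{B(x,s)}|\alpha|^2 .
\end{equation}
Here $C=C(n)$ if $\alpha$ has degree $0$ or $1$. In any degree, one may take $C=C(n,A)$ if $|\sec|\leq A/s^2$ on the ball.

The second is an eigenvalue count; see \cite{berard} and \cite{lott3}. Let $\Sigma$ be a closed connected $k$-manifold with $|\sec|\leq A/R^2$ and diameter at most $AR$. Then, in every degree and counting multiplicity,
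\begin{equation}\label{eq:count}
\#\{\text{eigenvalues of the Hodge Laplacian of $\Sigma$ in }[0,R^{-2}]\}\leq C(k,A).
\end{equation}
No lower volume bound is required.

\section{Infinite Dimensional Nullspace}

\begin{theorem}
Let $p\geq 6$ and $n=2p$. There is a complete smooth metric $g$ on $\R^n$ with positive sectional curvature which satisfies (\ref{eq:logs}), such that $\cH^p(\R^n,g)$ is infinite dimensional and consists of forms tending to zero at infinity.
\end{theorem}

We define a pair $(\rho,\phi)$, verify that it is admissible, and estimate the geometry of its warped Cheeger metric. We then construct the two families of forms required by Lemma \ref{lem:pair}. In this section $X\lesssim Y$ means $X\leq CY$ with $C$ independent of the point, and $X\approx Y$ means $X\lesssim Y\lesssim X$.

\subsection{The metric}

Let $q=p-4\geq2$ and $m=2q+1$, so that $m+7=n$. Write $x=(t,x')\in\R\times\R^{2q}$. For large $t$ set
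$$T=(\log t)^2,\qquad\Lambda_k=t\,T^{-k},\qquad z=x'/\Lambda_1 .$$
The scales that occur are listed below, from largest to smallest.

\begin{center}
\begin{tabular}{|l|l|}
\hline
Scale & Role\\
\hline
$D=\Lambda_1$ & radius of the cross section of $\Omega$\\
$\Lambda_5$ & depth of the support of the forms $\omega_i$\\
$L=\Lambda_{13}$ & depth of the channels\\
$\Lambda_{29}=\sqrt{\ell L}$ & size of $a$ at depth $L$ and beyond\\
$\Lambda_{33}$ & size of $\phi$ in the middle of $\Omega$\\
$\ell=\Lambda_{45}$ & size of $\phi$ in the channels\\
\hline
\end{tabular}
\end{center}

Since $q\geq2$, every ball in $S^{2q-1}$ contains an open set diffeomorphic to $S^q\times\R^{q-1}$. Choose infinitely many pairwise disjoint such sets $U_i$, each with coordinates $(\xi,w)\in S^q\times\R^{q-1}$. We regard $\xi$ and $w$ as functions of $z/|z|$, and we let
$$N_i=\{z: 1/2\leq|z|\leq1,\ z/|z|\in U_i,\ |w|\leq1\}.$$
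Choose smooth functions $f_i\geq0$ on $\R^{2q}$, compactly supported in the open cone over $U_i$, with $f_i=|w|^{2(q-1)}$ on $N_i$. Choose $\epsilon_i>0$ so small that $f=\sum\epsilon_if_i$ is smooth and $|f|,|\nabla f|,|\nabla^2f|\leq1/2$. Put
$$S=1-|z|^2,\qquad F=S+f(z),\qquad\psi=1+T^{12}F .$$

Let $t_0$ be large and $\epsilon>0$ small; they are chosen below, in this order. On $\{t>t_0/2,\ |z|<1\}$ let $\sigma=DS-D(t_0)$. Define
\begin{equation}\label{eq:data}
\Omega=\{\sigma\geq0\},\qquad P=\frac{\sigma L}{\sigma+L},\qquad\rho=\epsilon\,\ell P,\qquad\phi=\ell\psi=\ell+\Lambda_{33}F .
\end{equation}
The set $\Omega$ is closed in $\R^m$ and lies in $\{t\geq t_0\}$. On $\Omega$ we have $P\approx\min(\sigma,L)$.

\subsection{Admissibility}

\subsubsection{Concavity}

Let $\delta=2/\log t$. For $1\leq k\leq45$,
$$t\Lambda_k'/\Lambda_k=1-k\delta,\qquad t^2\Lambda_k''/\Lambda_k=-k\delta+O(\delta^2).$$
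So for $t_0$ large, each $\Lambda_k$ is increasing and concave, with $\Lambda_k'\approx T^{-k}$. In particular $\{t>t_0/2,\ |z|<1\}$ is convex, and $|dz|\lesssim1/D$ there.

\begin{lemma}\label{lem:conc}
Let $G$ be $S$ or $F$, and let $1\leq k\leq45$. If $t_0$ is large, then $\Lambda_kG(z)$ has negative definite Hessian on $\{t>t_0/2,\ |z|<1\}$. Its gradient is $O(\Lambda_k/D)$ and its Hessian is $O(\Lambda_k/D^2)$.
\end{lemma}

\begin{proof}
Differentiate along a straight line in $\R^m$, and put $\lambda=\dot t/t$. Since $x'=Dz$ is linear along the line,
$$\ddot z=-2(D'/D)\,\dot t\,\dot z-(D''/D)\,\dot t^{\,2}z .$$
Therefore
$$\frac{(\Lambda_kG)^{\cdot\cdot}}{\Lambda_k}=\nabla^2G(\dot z,\dot z)-2(k-1)\delta\lambda\langle\nabla G,\dot z\rangle
-\Big(\delta\big(kG-\langle\nabla G,z\rangle\big)+O(\delta^2)\Big)\lambda^2 .$$
On the unit ball we have $G\geq0$, $\nabla^2G\leq-1$, and
$$kG-\langle\nabla G,z\rangle\geq G-\langle\nabla G,z\rangle\geq1+|z|^2-\tfrac12 .$$
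So the second derivative, divided by $\Lambda_k$, is at most
$$-|\dot z|^2+C\delta|\lambda||\dot z|-(\delta/2-C\delta^2)\lambda^2 .$$
This is negative definite in $(\lambda,\dot z)$ when $\delta$ is small. The size estimates follow from $|\dot z|+|\lambda|\lesssim|\dot x|/D$.
\end{proof}

It follows that $\Omega$ is convex, $\nabla^2\sigma<0$, and $\phi$ is concave. Moreover
\begin{equation}\label{eq:der}
|\nabla\sigma|\lesssim1,\qquad|\nabla^2\sigma|\lesssim1/D,\qquad|\nabla\phi|\lesssim T^{-32}=\ell/L,\qquad|\nabla^2\phi|\lesssim1/t .
\end{equation}
The constants here do not grow with $t_0$. We fix $t_0$ so large that also $|\nabla\phi|\leq1$. Since $\phi\geq\ell>0$, condition 2 of Definition \ref{def:adm} holds.

\subsubsection{Convexity of the hypersurface}

As a function of the two variables $\sigma\geq0$ and $L>0$, the function $P$ has Hessian
$$-2(L\,d\sigma-\sigma\,dL)^2/(\sigma+L)^3 .$$
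Its first derivatives $P_\sigma=L^2/(\sigma+L)^2$ and $P_L=\sigma^2/(\sigma+L)^2$ satisfy $P_\sigma>0$, $P_L\geq0$ and $1/2\leq P_\sigma+P_L\leq1$. Hence, as a function on $\Omega$,
$$\nabla^2P<0,\qquad|\nabla P|\lesssim1,\qquad|\nabla^2P|\lesssim1/L .$$
Since $\partial_t\sigma=D'(1+|z|^2)$, we also have $\partial_tP\geq\frac12\min(D',L')\gtrsim T^{-13}$. In particular $\nabla\rho\ne0$ on $\partial\Omega$.

The hypersurface $Z$ is the zero set of $\Psi=|y|^2/(\epsilon\ell)-P$. The Hessian
$$\nabla^2\Psi=\frac2{\epsilon\ell}\Big|dy-\frac{\ell'}{\ell}\,y\,dt\Big|^2-\frac{|y|^2\ell''}{\epsilon\ell^2}\,dt^2-\nabla^2P$$
is positive definite. As $\II=\nabla^2\Psi/|\nabla\Psi|$ on $TZ$, condition 1 holds.

\subsubsection{The third condition}

We have $\rho\leq\epsilon\ell L$ and $|\nabla\rho|\leq C\epsilon\ell$, with $C$ independent of $\epsilon$. By (\ref{eq:der}),
$$3\rho\,|\nabla\rho|\,|\nabla\phi|\leq C\epsilon^2\ell^3\leq C\epsilon^2\phi^3 .$$
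We fix $\epsilon$ with $C\epsilon^2\leq1$. The pair $(\rho,\phi)$ is then admissible. Its warped Cheeger metric $g$ is complete, and it has positive sectional curvature by Lemma \ref{lem:curv}.

\subsection{Geometry at infinity}

The function $t$ is proper on $Z$. At a critical point $y=0$ and $x'=0$, so the only critical point is $o=(t_0,0,0)$. It is a nondegenerate minimum because $\II>0$. Thus $Z$ is diffeomorphic to $\R^n$, and
\begin{equation}\label{eq:end}
Z\cap\{t>R\}\cong S^{n-1}\times\R\qquad\text{for every }R>t_0 .
\end{equation}

We have $r\geq t-t_0$, since $x$ is $1$-Lipschitz. Conversely, join a point to $o$ by moving $x$ along a segment and keeping $y/|y|$ fixed. The function $a=\sqrt{\epsilon\ell P}$ is concave and $O(t)$ along the segment, so this path has length $O(t)$. Hence $r\approx t$ outside a compact set.

On $Z$ we have $|\nabla^2\Psi|\lesssim1/\ell$ and $|\nabla\Psi|\geq-\partial_t\Psi\geq\partial_tP\gtrsim T^{-13}$. So $|\II|\lesssim T^{58}/t$. Lemma \ref{lem:curv} and (\ref{eq:der}) now give $\sec\lesssim T^{116}/t^2$.

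Where $|z|\leq1/2$ and $t$ is large, we have $a\approx\Lambda_{29}$ and $b\approx\Lambda_{33}$. The volume of $Z\cap\{t\leq R\}$ is therefore at least a constant times $\int_{R/2}^RD^{2q}\Lambda_{29}^4\Lambda_{33}^3\,dt$. This proves both parts of (\ref{eq:logs}).

\subsection{A closed form along each channel}

Fix $i$. Constants may now depend on $i$. On $\{z\in N_i\}$ we use the coordinates $(t,\sigma,\xi,w)$, and we write $d\xi$ for the volume form of $S^q$, which is a closed $q$-form. In the Euclidean metric of $\R^m$,
\begin{equation}\label{eq:coord}
|d\xi|\lesssim D^{-q},\qquad dV\approx D^{2q}\,dt\,dS\,d\xi\,dw=D^{2q-1}\,dt\,d\sigma\,d\xi\,dw .
\end{equation}
Here $F=S+\epsilon_i|w|^{2(q-1)}$ and $T^{12}S=(\sigma+D(t_0))/L$. Hence
\begin{equation}\label{eq:psi}
\psi_*\leq\psi\lesssim\psi_*+\sigma/L,\qquad\text{where }\psi_*=1+\epsilon_iT^{12}|w|^{2(q-1)} .
\end{equation}
Note that $\psi_*$ does not depend on $\sigma$.

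On $\Omega\cap\{z\in N_i\}$ define
$$v_i=\chi(T^4F)\,\Big(1-\chi\Big(\frac{\sigma}{\ell\psi^3}\Big)\Big)\,\big(1-\chi(t/t_i)\big).$$
If $t_i$ is large, the support of $v_i$ stays away from $|w|=1$, from $|z|=1/2$, and from $\partial\Omega$. So $v_i\,d\xi\wedge c$ extends by zero to a smooth form on $Z$. Let
$$\omega_i=d(v_i\,d\xi\wedge c)=dv_i\wedge d\xi\wedge c\pm12\,v_i\,d\xi\wedge\nu .$$
This is a closed form of degree $q+4=p$.

\begin{lemma}\label{lem:omega}
The form $\omega_i$ is in $L^2$.
\end{lemma}

\begin{proof}
On the support of $v_i$ we have $F\leq2T^{-4}$. Therefore
\begin{equation}\label{eq:supp}
\ell\psi^3\leq\sigma\leq2\Lambda_5,\qquad\psi\lesssim T^8,\qquad|w|^{q-1}\lesssim T^{-2}.
\end{equation}
In particular $\ell\psi^3\lesssim\Lambda_{21}\leq L$, and so $a^2\approx\ell\min(\sigma,L)\gtrsim\ell^2\psi^3\geq\phi^2$. It follows that $b\approx\phi$ and that $|\nabla a|=|\nabla\rho|/2a\lesssim1$. Thus on the support of $v_i$,
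\begin{equation}\label{eq:h}
\bar g\approx|dx|^2,\qquad h\approx\frac{\min(\sigma,L)^2}{\ell\psi^3}.
\end{equation}

We claim that for fixed $t\geq2t_i$, $\xi$ and $w$,
\begin{equation}\label{eq:line}
\int\big(h\,|dv_i|^2+h^{-1}v_i^2\big)\,d\sigma\lesssim1 .
\end{equation}
There are four contributions. We use the identity $L^2/(\ell T^{24})=\Lambda_5$.

\begin{enumerate}
\item \emph{The term $h^{-1}v_i^2$ for $\sigma\leq L$.} Here $\psi\approx\psi_*$ by (\ref{eq:psi}). The contribution is at most a constant times
$$\int_{\ell\psi_*^3}^\infty\ell\psi_*^3\,\sigma^{-2}\,d\sigma=1 .$$

\item \emph{The term $h^{-1}v_i^2$ for $\sigma\geq L$.} Here $h^{-1}\lesssim\ell T^{24}/L^2=1/\Lambda_5$, and $\sigma$ ranges over an interval of length at most $2\Lambda_5$.

\item \emph{The derivative of the first cutoff.} On its support $F\approx T^{-4}$. So $\psi\approx T^8$ and $h\lesssim\Lambda_5$. Also $|d(T^4F)|\lesssim T^4/D=1/\Lambda_5$. The integrand is again $O(1/\Lambda_5)$ on an interval of length at most $2\Lambda_5$.

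\item \emph{The derivative of the second cutoff.} On its support $\sigma\approx\ell\psi^3\lesssim L$. So $\sigma\approx\ell\psi_*^3$ and $h\approx\sigma$. Since $|d\psi|\lesssim T^{12}/D=1/L$,
$$\Big|d\log\frac{\sigma}{\ell\psi^3}\Big|\lesssim\frac1\sigma+\frac1t+\frac1L\lesssim\frac1\sigma .$$
The integrand is $O(1/\sigma)$ on an interval whose endpoints have bounded ratio.
\end{enumerate}
This proves (\ref{eq:line}).

By (\ref{eq:supp}), $w$ ranges over a set of measure $O(T^{-2})$. The region $t\leq2t_i$ is compact. Combining (\ref{eq:norms}), (\ref{eq:coord}), (\ref{eq:h}) and (\ref{eq:line}), we obtain
$$\|\omega_i\|^2\lesssim1+\int_{2t_i}^\infty D^{-2q}D^{2q-1}T^{-2}\,dt=1+\int_{2t_i}^\infty\frac{dt}{t(\log t)^2}<\infty .\qedhere$$
\end{proof}

\subsection{The dual forms}

Let $\mu$ be a smooth $q$-form on $\R\times\R^{q-1}$ with integral $1$ and compact support in $(1,2)\times\{|w|<1\}$. On $\{z\in N_i\}$, let $\tau_i$ be the pullback of $\mu$ by the map
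$$\big(T^{12}S,\ T^{6/(q-1)}w\big).$$
Since $\mu$ has top degree, $\tau_i$ is closed. On its support $S\approx T^{-12}$ and $|w|^{q-1}\leq T^{-6}$. Hence, for large $t$, on this support
$$\sigma\approx L,\qquad F\approx T^{-12},\qquad\psi\approx1,\qquad\sigma/(\ell\psi^3)\approx T^{32}.$$
So there is $t_i'$ such that over $\{t>t_i'\}$ the form $\tau_i$ is supported where $v_i=1$. There (\ref{eq:h}) applies and gives $h\approx L^2/\ell=t\,T^{19}$.

By (\ref{eq:cs}), the form $\tau_i\wedge\nu$, extended by zero, is a smooth closed $p$-form on $Z\cap\{t>t_i'\}$. It is exact there, by (\ref{eq:end}) and because $0<p<n-1$. Cutting off a primitive, we obtain a smooth closed $p$-form $\Theta_i$ on all of $Z$ which equals $\tau_i\wedge\nu$ for $t\geq2t_i'$.

\begin{lemma}\label{lem:theta}
The form $\Theta_i$ is in $L^2$.
\end{lemma}

\begin{proof}
On the support of $\tau_i$, the differential of $T^{12}S$ is $O(T^{12}/D)$. The differential of each component of $T^{6/(q-1)}w$ is $O(T^{6/(q-1)}/D)$. Hence $|\tau_i|\lesssim T^{18}D^{-q}$. For fixed $t$, the support has volume $O(D^{2q}T^{-18})$. By (\ref{eq:norms}),
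$$\|\Theta_i\|^2\lesssim1+\int_{2t_i'}^\infty\frac{T^{36}D^{-2q}\cdot D^{2q}T^{-18}}{t\,T^{19}}\,dt=1+\int_{2t_i'}^\infty\frac{dt}{t(\log t)^2}<\infty .\qedhere$$
\end{proof}

\subsection{Conclusion of the proof}

By Lemmas \ref{lem:omega} and \ref{lem:theta}, $\omega_i\wedge\Theta_j$ is integrable. Stokes' theorem gives
$$\int_Z\omega_i\wedge\Theta_j=\lim_{R\to\infty}\int_{Z\cap\{t=R\}}v_i\,d\xi\wedge c\wedge\tau_j\wedge\nu .$$
If $i\neq j$, the integrand vanishes because $N_i$ and $N_j$ are disjoint. If $i=j$, then $v_i=1$ on the support of $\tau_i$. By Fubini's theorem and (\ref{eq:cs}), the integral is
$$\pm\int_{S^q}d\xi\cdot\int_{\R^q}\mu\cdot\int_{S^7}c\wedge\nu=\pm\vol(S^q)\vol(S^7)\neq0 .$$
Lemma \ref{lem:pair} shows that $\dim\cH^p(Z)=\infty$.

Finally, let $\omega\in\cH^p(Z)$, and consider a point at large distance $r$ from $o$. By (\ref{eq:logs}), the curvature is at most $1/r$ on the ball of radius $\sqrt r$ about this point. By (\ref{eq:logs}) and the Bishop--Gromov inequality, the volume of this ball is at least a constant times $r^{n/2}(\log r)^{-N}$. So (\ref{eq:mv}) shows that $|\omega|\to0$ at infinity. This completes the proof of Theorem 1.\qed

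\begin{proof}[Proof of Corollary \ref{cor}]
By Hodge duality it suffices to find oriented examples with $p\leq n/2$. Take the manifold of Theorem 1 in dimension $2p$. If $n>2p$, take its product with a round $S^{n-2p}$. Its $L^2$ harmonic $p$-forms pull back to bounded $L^2$ harmonic forms on the product. The curvature is nonnegative and bounded, so we may rescale to get $\sec\leq1$.
\end{proof}

\section{Finite Dimensional Nullspace}

\begin{theorem}
Let $Z$ be a complete connected noncompact $n$-manifold with $\sec\geq 0$.
\begin{enumerate}
\item If $\sec\leq K/r^2$ outside a compact set, then $\dim\cH^p(Z)\leq C(n,K)$ for every $p$.
\item If $p\leq 2$ or $p\geq n-2$, then $\dim \cP^p_d(Z)\leq C(n,d)$. If in addition the curvature is bounded, then $\dim\cH^p(Z)\leq C(n)$ in these degrees.
\end{enumerate}
\end{theorem}

Passing to a double cover changes $r$ by a bounded amount, so we may assume that $Z$ is oriented, at the cost of replacing $K$ by $K+1$. The degrees $0$ and $n$ are trivial. We assume $1\leq p\leq n-1$.

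\subsection{Quadratic curvature decay}

The forms $\omega\in\cH^p(Z)$ for which both $\omega$ and $*\omega$ are exact form a subspace of codimension at most $b_p(Z)+b_{n-p}(Z)\leq C(n)$. Let $V$ be a finite dimensional space of such forms. Let $E=\sum|\omega_i|^2$, where $\{\omega_i\}$ is an $L^2$ orthonormal basis of $V$. Then $E$ is integrable, and $|\omega|^2\leq E$ for every unit vector $\omega\in V$.

For large $R$, Lemma \ref{lem:cross} and the coarea formula give a level set $\Sigma=\Sigma_s$ with
$$R\int_\Sigma E\leq C\int_{Z\setminus B_R}E .$$
It bounds a compact domain $Z_s\supset B_R$. By Lemma \ref{lem:cross} and (\ref{eq:count}), the Hodge Laplacian on $p$-forms of $\Sigma$ has at most $k_0=k_0(n,K)$ eigenvalues in $[0,R^{-2}]$.

Suppose that $\dim V>k_0$. Then some unit vector $\omega\in V$ restricts to a closed form on $\Sigma$ which is orthogonal to all the corresponding eigenforms. By the Hodge decomposition on $\Sigma$, this restriction is $d\alpha'$ with $\|\alpha'\|_{L^2(\Sigma)}\leq R\|\omega\|_{L^2(\Sigma)}$. Write $\omega=d\alpha$ on $Z$. On $\Sigma$ the form $\alpha-\alpha'$ is closed and $*\omega$ is exact, so their product has integral zero. Thus
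$$1-\int_{Z\setminus B_R}E\leq\int_{Z_s}|\omega|^2=\int_\Sigma\alpha\wedge*\omega=\int_\Sigma\alpha'\wedge*\omega\leq R\int_\Sigma E\leq C\int_{Z\setminus B_R}E .$$
This is impossible for large $R$. Hence $\dim V\leq k_0$, which proves the first part.

\subsection{Degrees at most two}

By Hodge duality we may take $p\in\{1,2\}$. The exact forms have codimension at most $C(n)$ in $\cP^p_d(Z)$. Let $V\subset\cP^p_d(Z)$ be a space of exact forms of finite dimension $k$.

For $\omega\in V$, let $\alpha_R(\omega)$ be the weak solution of $d\alpha=\omega$ on $B_R$ of least $L^2$ norm, and let
$$Q_R(\omega)=\int_{B_R}|\alpha_R(\omega)|^2 .$$
The form $\alpha_R(\omega)$ depends linearly on $\omega$. By minimality it is coclosed, so $\Delta\alpha_R(\omega)=d^*\omega=0$ on $B_R$. The quadratic forms $Q_R$ on $V$ are nondecreasing in $R$, and they are positive definite for large $R$.

We first bound their growth. Write $\omega=d\alpha_0$ on $Z$. The homotopy formula for the Lipschitz flow of section \ref{sec:bus} shows that
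$$\Phi_{4R}^*\alpha_0-\int_0^{4R}\iota_{\partial_s}\Phi^*\omega\,ds$$
is a weak primitive of $\omega$ on $B_R$. By (\ref{eq:flow}), the first term is bounded independently of $R$, and the second is $O(R^{d+1})$. Hence $Q_R(\omega)=O(R^{2d+2+n})$.

Put $A=2^{2d+3+n}$. There must be a large $R$ with $\det Q_{2R}\leq A^k\det Q_R$, since otherwise $\det Q_R$ would grow too fast. Let $\omega_1,\dots,\omega_k$ be orthonormal for $Q_{2R}$, and let $\alpha_i=\alpha_{2R}(\omega_i)$. The inequality of arithmetic and geometric means, and the minimality of $\alpha_R$, give
\begin{equation}\label{eq:trace}
\frac kA\leq\sum_iQ_R(\omega_i)\leq\int_{B_R}\sum_i|\alpha_i|^2 .
\end{equation}

The function $\sum_i|\alpha_i|^2$ does not depend on the orthonormal basis. Given $x\in B_R$, choose the basis so that at most $n$ of the $\alpha_i$ are nonzero at $x$. The $\alpha_i$ have degree $0$ or $1$, so (\ref{eq:mv}) applies on $B(x,R)$ with no upper curvature bound. With the Bishop--Gromov inequality it gives
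$$\sum_i|\alpha_i(x)|^2\leq\frac{C(n)}{\vol B(x,R)}\leq\frac{C(n)}{\vol B_R}.$$
By (\ref{eq:trace}), $k\leq C(n)A$. This bounds $\dim\cP^p_d(Z)$.

Suppose finally that the curvature is bounded. The Bishop--Gromov inequality gives $\vol B(x,1)\geq(1+r(x))^{-n}\vol B_1$. Then (\ref{eq:mv}) on unit balls shows that $\cH^p(Z)\subset\cP^p_{n/2}(Z)$, and the last assertion follows.\qed

\begin{thebibliography}{99}

\bibitem{akl} M. Anderson, P. Kronheimer and C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. 125 (1989), 637--642.

\bibitem{at} C. Ann\'e and J. Takahashi, \emph{Partial collapsing and the spectrum of the Hodge--de Rham operator}, Anal. PDE 8 (2015), 1025--1050.

\bibitem{berard} P. B\'erard, \emph{From vanishing theorems to estimating theorems: the Bochner technique revisited}, Bull. Amer. Math. Soc. 19 (1988), 371--406.

\bibitem{besse} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.

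\bibitem{carron} G. Carron, \emph{$L^2$ harmonics forms on non compact manifolds}, arXiv:0704.3194.

\bibitem{cheeger} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Diff. Geom. 8 (1973), 623--628.

\bibitem{cc} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below, III}, J. Diff. Geom. 54 (2000), 37--74.

\bibitem{cg} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem{cgt} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Diff. Geom. 17 (1982), 15--53.

\bibitem{cs} J.-T. R. Chen and C.-J. A. Sung, \emph{Dimension estimate of polynomial growth harmonic forms}, J. Diff. Geom. 73 (2006), 167--183.

\bibitem{cm} T. Colding and W. Minicozzi, \emph{Harmonic functions on manifolds}, Ann. of Math. 146 (1997), 725--747.

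\bibitem{cui} J. Cui, \emph{On the space of harmonic forms and Schr\"odinger heat equations on noncompact manifolds}, arXiv:2610.07617.

\bibitem{gromov} M. Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem{hhm} T. Hausel, E. Hunsicker and R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. 122 (2004), 485--548.

\bibitem{hitchin} N. Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. 211 (2000), 153--165.

\bibitem{li} P. Li, \emph{Harmonic sections of polynomial growth}, Math. Res. Lett. 4 (1997), 35--44.

\bibitem{libook} P. Li, \emph{Geometric Analysis}, Cambridge University Press, 2012.

\bibitem{lott1} J. Lott, \emph{On the spectrum of a finite-volume negatively-curved manifold}, Amer. J. Math. 123 (2001), 185--205.

\bibitem{lott2} J. Lott, \emph{Remark about the spectrum of the $p$-form Laplacian under a collapse with curvature bounded below}, Proc. Amer. Math. Soc. 132 (2004), 911--918.

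\bibitem{lott3} J. Lott, \emph{Collapsing and the differential form Laplacian: the case of a singular limit space}, arXiv:math/0201289.

\bibitem{petrunin} A. Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surveys in Differential Geometry XI (2007), 137--201.

\bibitem{rowlett} J. Rowlett, \emph{Spectral geometry and asymptotically conic convergence}, Comm. Anal. Geom. 16 (2008), 735--798.

\bibitem{shar} V. Sharafutdinov, \emph{The Pogorelov--Klingenberg theorem for manifolds homeomorphic to $\R^n$}, Siberian Math. J. 18 (1977), 649--657.

\bibitem{tam} L.-F. Tam, \emph{A note on harmonic forms on complete manifolds}, Proc. Amer. Math. Soc. 126 (1998), 3097--3108.

\bibitem{weinstein} A. Weinstein, \emph{Fat bundles and symplectic manifolds}, Adv. Math. 37 (1980), 239--250.

\end{thebibliography}

\end{document}
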